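\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\s}{\mathfrak s}
\newcommand{\eps}{\varepsilon}
\newcommand{\spinc}{\mathrm{spin}^{\mathrm c}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dv}{div}

\title{\large\bf MOVES OF FIXED GENUS FOR OPEN BOOK\\ DECOMPOSITIONS OF 3-MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Any two open book decompositions of genus at most $g$ of a closed oriented 3-manifold are related, without ever exceeding genus $g$, by Hopf plumbings and deplumbings and at most one special move of Piergallini and Zuddas. We also determine when that move can be omitted. For $g\geq 1$ this happens exactly when the two $\spinc$ structures agree, and then there is a common stabilization of genus $g$. For $g=0$ there is exactly one further obstruction. The proofs rest on the theorems of Kirby and Markov and use no contact topology. In particular, they give a topological proof of the Giroux--Goodman theorem and of Harer's conjecture.

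\medskip\noindent
{\sl Key words and phrases}: open book decomposition, fibered link, Hopf plumbing, closed braid, Kirby calculus.

\medskip\noindent
{\sl 2020 Mathematics Subject Classification}: 57K30, 57K10, 57K20, 57R65.
\end{abstract}

\section*{Introduction}

Let $M$ be a closed, connected, oriented 3-manifold. An \emph{open book decomposition} of $M$, or simply an \emph{open book}, is a link, the \emph{binding}, with a fibration of its complement over the circle by the interiors of Seifert surfaces, the \emph{pages}. The \emph{genus} of the open book is that of its pages, and open books of genus zero are called \emph{planar}. Every $M$ has an open book by a theorem of Alexander \cite{Al}, and even a planar one (see Rolfsen \cite{Rf}).

New open books on $M$ arise by \emph{stabilization}, that is by plumbing a positive or negative Hopf band to a page. Harer \cite{Ha} proved that stabilization and a second operation, called \emph{twisting}, generate all the open books on $M$ from any given one. He conjectured that twisting is superfluous for $M=S^3$. Giroux and Goodman \cite{GG} settled this conjecture by showing that two open books have a common stabilization if and only if their plane fields define the same $\spinc$ structure. Their argument depends on the Giroux correspondence \cite{Gi} and on Eliashberg's classification of overtwisted contact structures \cite{El1}. The search for a topological proof motivates the recent work of Bode and Hsueh \cite{BH}.

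Apostolakis, Piergallini and Zuddas \cite{APZ} replaced twisting by local moves coming from Lefschetz fibrations. Using the Giroux--Goodman theorem, Piergallini and Zuddas \cite{PZ} then showed that any two open books on $M$ are related by isotopies, stabilizations, finitely many \emph{special $\partial U$ moves}, and their inverses. A special $\partial U$ move just punches two holes in the page. Nevertheless, none of these results bounds the genus of the intermediate open books.

In this paper we prove that the genus never has to be increased and that one special move is enough. Namely, any two open books on $M$ of genus at most $g$ are related by isotopies, stabilizations, destabilizations and \emph{at most one} special $\partial U$ move, \emph{through open books of genus at most $g$} (Theorem \ref{one/thm}). Both bounds are optimal.

We also decide when the special move is needed (Theorem \ref{class/thm}). For $g\geq1$, two open books of genus at most $g$ have a common stabilization of genus $g$ if and only if their $\spinc$ structures agree. For $g=0$ this is false, and the complete invariant is the homotopy class of the plane field, shifted by the negative index of a quadratic form. For instance, the planar open books of $S^3$ fall into infinitely many classes under planar stabilization, and all these classes merge in genus one. No contact topology is used, so the theorem of Giroux and Goodman is a consequence of our results.

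We present an open book of genus $g$ by surgery on a closed pure braid in a fixed open book of $S^3$. Then we extend this presentation to all framed closed braids, by splitting their components into pieces with one strand. The main point is that the choices involved affect the result only by stabilizations that preserve the genus (Sections \ref{holes/sec} and \ref{braids/sec}). The theorems of Markov and Kirby then reduce the problem to a calculus of framed links with Chern vectors (Section \ref{kirby/sec}). Such links were used by Deloup and Massuyeau \cite{DM} to present $\spinc$ 3-manifolds. The translation of Kirby moves into braid moves goes back to Ko and Smolinsky \cite{KS} and to Lambropoulou and Rourke \cite{LR}, and the reduction of handle slides to slides over unknots is due to Fenn and Rourke \cite{FR}.

\section{Open book decompositions of 3-manifolds}\label{ob/sec}

All diffeomorphisms preserve orientations. A \emph{surface} $F$ is compact, connected and oriented, has non-empty boundary, and carries a finite set of labelled marked points in its interior. Curves and arcs are simple and miss the marked points. We denote by $\M(F)$ the group of isotopy classes of diffeomorphisms that fix $\partial F$ pointwise and permute the marked points respecting the labels. The positive Dehn twist along a curve or a boundary component $c$ is denoted by $t_c$.

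A \emph{closed braid} in an open book is an oriented link that misses the binding and is positively transverse to the pages. A \emph{pair} $(F,\phi)$, with $\phi\in\M(F)$, determines up to diffeomorphism a 3-manifold, an open book with monodromy $\phi$, and a labelled closed braid, the suspension of the marked points.

A \emph{Markov stabilization} of a closed braid is its band sum with a small meridian of the binding, through a positively or negatively half-twisted band that follows an arc in a page. It adds a marked point near $\partial F$ and multiplies $\phi$ by a half twist.

\begin{theorem}[Skora \cite{Sk}, Sundheim \cite{Su}]\label{markov/thm}
In any open book, every oriented link is isotopic to a closed braid. Two closed braids are isotopic as links if and only if they are related by isotopies through closed braids, Markov stabilizations and their inverses.
\end{theorem}

We use the second assertion only in $S^3$, but for links with labelled components. That version follows from the unlabelled one. Indeed, add to each component a large number of meridians, as closed braids with one strand, in such a way that these numbers identify the components. Then apply the theorem and forget the meridians.

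A stabilization of an open book is the plumbing of a Hopf band along an arc of a page. It is supported in a ball around the arc (see \cite{GG}). If the ends of the arc lie on the same binding component, the genus is unchanged and we call the stabilization \emph{genus-preserving}. Otherwise the genus increases by one.

In terms of pairs, let $b\subset F$ be an arc joining two different boundary components. Let $F_b$ be the result of cutting $F$ along $b$, so that $\M(F_b)$ is the stabilizer of $b$ in $\M(F)$. If $c$ is a curve crossing $b$ once and $\phi_1,\phi_2\in\M(F_b)$, then
$$(F,\phi_1t_c^{\pm1}\phi_2)\ \text{ is a genus-preserving stabilization of }\ (F_b,\phi_1\phi_2).$$
We say that the first pair \emph{destabilizes along $b$} to the second. We denote by $\sim$ the equivalence relation on pairs generated by conjugation, genus-preserving stabilization, and Markov stabilization of the closed braid.

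An \emph{ear} is a band attached to two adjacent intervals of one boundary component. Adding an ear is the same as punching a hole near the boundary, the cocore of the band being a short arc from the hole to the boundary. Mapping classes are extended over ears by the identity. A curve $d\subset F$ can be \emph{pushed over an ear} along an arc. The resulting curve $d'$ crosses the cocore once, and $d$, $d'$ and the hole bound a pair of pants. The product $t_dt_{d'}^{-1}$ pushes the hole once around $d$.

We say that two open books on $M$ are \emph{stably equivalent in genus $g$} if they have isotopic iterated stabilizations of genus $g$. For positive stabilizations, and with no condition on the genus, the following fact is proved by Licata and V\'ertesi \cite{LV}.

\begin{lemma}\label{common/thm}
Two open books of genus $g$ on $M$ that are related by isotopies, genus-preserving stabilizations and their inverses are stably equivalent in genus $g$. Similarly, two closed braids related as in Theorem \ref{markov/thm} have a common iterated Markov stabilization.
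\end{lemma}

\begin{proof}
Consider two genus-preserving stabilizations of the same open book. Move the two arcs into different pages, and slide their ends into two disjoint short intervals of the binding, one for each arc. The plumbings now take place in disjoint balls, and each of them still preserves the genus after the other one is performed. So they have a common genus-preserving stabilization, at distance one from each. By induction, all the stabilizations in a sequence can be put before all the destabilizations. The same argument applies to Markov stabilizations.
\end{proof}

The marked points only serve to recover isotopy from diffeomorphism, by means of the next lemma. For $M=S^3$ they can be ignored.

\begin{lemma}\label{rigid/thm}
There is an oriented labelled link $H\subset M$ with the following property. Let $\F$ and $\F'$ be open books of genus $g$ on $M$, and isotope $H$ to a closed braid in each of them. If the two resulting pairs are equivalent under $\sim$, then $\F$ and $\F'$ are stably equivalent in genus $g$.
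\end{lemma}

\begin{proof}
By Myers \cite{My} and Thurston's hyperbolization theorem, $M$ contains a knot whose exterior $X$ is hyperbolic. The group $\mathrm{Out}(\pi_1X)$ is finite by Mostow rigidity, and each of its non-trivial elements moves some conjugacy class \cite{MO}. Choose one such class for each element, and represent it by an oriented knot in $X$. Let $H$ consist of all these knots and the first one, with different labels. A diffeomorphism of $M$ preserving each oriented component of $H$ induces the trivial outer automorphism of $\pi_1X$. By Waldhausen \cite{Wa} it is isotopic to the identity on $X$, and hence on $M$.

Now perform inside $M$ the moves relating the two pairs. They transform $\F$ into an open book $\F''$, and they change $H$ only by isotopy. Some diffeomorphism of $M$ takes $\F''$ to $\F'$ and preserves $H$ up to isotopy. It is therefore isotopic to the identity, and Lemma \ref{common/thm} applies.
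\end{proof}

Next, we recall from \cite{GG,NR} the invariants of an open book $\F$. Its plane field $\xi_\F$ is tangent to the pages away from the binding. Near the binding it is the kernel of $u(\rho)\,dz+\rho^2d\theta$ in cylindrical coordinates, where $u$ is a bump function. The group $\pi_3(S^2)=\Z$ acts on the homotopy classes of oriented plane fields on $M$. The orbits are the $\spinc$ structures, and they form a torsor over $H^2(M)=H_1(M)$. The stabilizer of the orbit $\s$ is $\dv(\s)\Z$, where $\dv(\s)$ is the divisibility of $c_1(\s)$ modulo torsion. We denote by $\s_\F$ the orbit of $[\xi_\F]$. A positive stabilization does not change $[\xi_\F]$, and a negative one adds $1$ to it. On $S^3$ we identify $[\xi_\F]$ with an integer $\lambda(\F)$, the \emph{enhanced Milnor number}, which is $0$ for the open book with disk pages.

Suppose that $\F$ is planar, with page $F$ and monodromy $\phi=\prod_it_{c_i}^{\eps_i}$. On $H_1(F,\partial F)$ consider the symmetric form
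$$Q_\F(x,y)=\textstyle\sum_i\eps_i\,(x\cdot c_i)(y\cdot c_i).$$
Closed curves in $F$ have zero algebraic intersection, so up to a universal sign this is the intersection of $\phi(x)-x\in H_1(F)$ with $y$. Hence $Q_\F$ does not depend on the factorization. Let $n_-(\F)$ be its negative index, and put
$$\nu(\F)=[\xi_\F]-n_-(\F).$$
Under a planar stabilization of sign $\eps$, the cocore of the new band has square $\eps$ and its orthogonal complement is the old form. So $Q_\F$ becomes $Q_\F\oplus\langle\eps\rangle$, and \emph{$\nu$ is invariant under planar stabilizations of both signs}.

Finally, we describe the \emph{special $\partial U$ move} of \cite[Section 3]{PZ}. Choose a curve $\gamma\subset F$ and a sign $\eps$. Punch two holes $h_+$ and $h_-$ side by side near the boundary, and let $\gamma'$ be the result of pushing $\gamma$ over both of them along a single arc. The move is
\begin{equation}\label{U/eq}
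\phi\ \longmapsto\ t_{h_+}t_{h_-}^{-1}\,t_{\gamma'}^{\eps}t_\gamma^{-\eps}\,\phi .
\end{equation}
If $\phi$ is written with a first factor $t_\gamma^\eps$, the move replaces that factor by $t_{h_+}t_{h_-}^{-1}t_{\gamma'}^\eps$. A disk around the two holes sweeps out a solid torus in $M$, and the move performs two cancelling surgeries on parallel copies of its core. So it produces an open book of the same genus on $M$, and it changes nothing outside that solid torus.

\section{Sliding holes along arcs}\label{holes/sec}

The two lemmas of this section contain all the non-obvious stabilizations that we need.

\begin{lemma}\label{slide/thm}
Let $e\subset F$ be an arc joining two different boundary components $\partial_1$ and $\partial_2$. Let $F^\circ$ be obtained by punching a hole $h$ next to $e$, and let $a_i$ be the arc parallel to $e$ that joins $h$ to $\partial_i$. Cutting $F^\circ$ along $a_i$ gives back $F$, so every $\psi\in\M(F)$ determines a class $\psi^{(i)}\in\M(F^\circ)$ fixing $a_i$. If $w\in\M(F^\circ)$ fixes $e$, then
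$$(F^\circ,\psi^{(1)}w)\sim(F^\circ,\psi^{(2)}w).$$
\end{lemma}

\begin{proof}
Call $e$ a \emph{Hopf arc} for $\psi$ if $\psi=t_c^{\pm1}\psi'$, where $c$ crosses $e$ once and $\psi'$ fixes $e$. In this case we can take $\psi'$ to be the identity on a neighborhood of $\partial_1\cup e\cup\partial_2$ containing $h$, $a_1$ and $a_2$. So the two extensions of $\psi'$ coincide, and both pairs destabilize along $e$ to the same pair. We reduce the general case to this one.

Fill $\partial_1$ with a disk. The stabilizer of $e$ surjects onto the mapping class group of the filled surface. By the Birman exact sequence \cite{FM}, the kernel of the filling homomorphism is generated by $t_{\partial_1}$ and by the pushes of $\partial_1$ along simple loops that meet $e$ only at the base point. Such a push is the product of a twist along a curve crossing $e$ once and a twist along a curve missing $e$. The set of curves crossing $e$ once is invariant under the stabilizer of $e$, so we can write
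$$\psi=t_{d_m}^{\eps_m}\cdots t_{d_1}^{\eps_1}\psi_0,$$
where $\psi_0$ fixes $e$, each $d_j$ crosses $e$ once, and $\eps_j=\pm1$. We may assume $m\geq1$.

Think of $e$ as vertical, with $\partial_1$ at the bottom and $h$ on its left. Let $R$ be a thin rectangle with left side $e$, on which $\psi_0$ and $w$ are the identity, and which each $d_j$ crosses horizontally. Divide $R$ into $m$ strips by vertical arcs $e=e_0,e_1,\dots,e_m$. We consider these arcs up to isotopies that slide their ends along the bottom and the top of $R$.

In the $j$-th strip punch a hole $h_j$, forming an ear either at the bottom or at the top. Let $d_j'$ be obtained by pushing $d_j$ over this ear inside the strip. The product $p_j=t_{d_j}^{\eps_j}t_{d_j'}^{-\eps_j}$ pushes $h_j$ once around $d_j$, in opposite directions for the two positions of $h_j$. Choose the position for which $h_j$ leaves its strip through $e_j$ and comes back through $e_{j-1}$. Since $h_j$ is the only hole between these two arcs, $p_j(e_{j-1})=e_j$. Hence $p_m\cdots p_1\psi_0(e)=e_m$.

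Add one more ear at $\partial_1$, to the right of $R$, and call $\widetilde F$ the resulting surface. Let $c_0\subset\widetilde F$ be a curve parallel to $\partial_1$. Let $c$ bound a thin neighborhood of the union of $\partial_1$ with a lower part of $R$ containing $h_1,\dots,h_m$. Then $c$ crosses $e$ once, and $t_c^\eps t_{c_0}^{-\eps}$ pushes a disk containing $h_1,\dots,h_m$ once around $\partial_1$. As above, it takes $e$ to $e_m$ for one of the signs $\eps$. For this sign,
$$\widetilde\psi=t_{c_0}^\eps\,p_m\cdots p_1\psi_0\quad\text{satisfies}\quad\widetilde\psi(e)=t_c^\eps(e).$$
So $e$ is a Hopf arc for $\widetilde\psi$, and $(\widetilde F^\circ,\widetilde\psi^{(1)}w)\sim(\widetilde F^\circ,\widetilde\psi^{(2)}w)$.

In each of these two pairs, the only factor that moves the cocore of the last ear is the twist along $c_0$, which crosses it once. After destabilizing along that cocore, the only factor that moves the cocore of the $j$-th ear is the twist along $d_j'$. Destabilizing $m$ more times, we get $(F^\circ,\psi^{(i)}w)$.
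\end{proof}

From now on, one boundary component $\partial_0$ of $F$ is distinguished. The other ones are called \emph{holes}, and each is parametrized by $S^1$, so that it has a base point. A \emph{permuting class} is defined like an element of $\M(F)$, except that it may permute the holes compatibly with their parametrizations. It is \emph{pure} if it belongs to $\M(F)$.

For an arc $e$ joining two different holes $h_1$ and $h_2$, let $[e]$ be the curve that bounds a regular neighborhood of $h_1\cup e\cup h_2$. If $e$ ends at the base points, let $\rho_e$ be the rigid half twist of this neighborhood, which reverses $e$ and satisfies $\rho_e^2=t_{[e]}$. We put
$$\sigma_e=\rho_e\,t_{h_1}^{-1}t_{h_2}^{-1}.$$
Then $\Psi\sigma_e\Psi^{-1}=\sigma_{\Psi(e)}$ for every permuting class $\Psi$. We say that an arc \emph{runs once} over an ear if it crosses the cocore exactly once.

\begin{lemma}\label{split/thm}
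Let $\Psi$ be a permuting class of $F$ that exchanges two holes $h_1,h_2$ and fixes the others, and let $\eta=\pm1$. Attach an ear $B$ at $\partial_0$, and let $e\subset F\cup B$ be an arc that joins the base points of $h_1$ and $h_2$ and runs once over $B$. Then the $\sim$-class of $(F\cup B,\sigma_e^\eta\Psi)$ depends neither on $e$ nor on the position of $B$ along $\partial_0$.
\end{lemma}

\begin{proof}
The ear can be moved by rotating a collar of $\partial_0$, which commutes with $\Psi$. So only $e$ matters. Let $b$ be the cocore of $B$.

\smallskip
\emph{Step 1. The class does not change if $e$ is passed across a hole $h\neq h_1,h_2$ of $F$.} Let $e'$ be the new arc. Take two parallel arcs $a_1,a_2$ that start from $h$, follow $e$ to a foot of $B$, and end on the two sides of that foot. Then $a_1\cup h\cup a_2$ is parallel to $b$, and we may assume that $e$ misses $a_1$ and $e'$ misses $a_2$. Choose an arc $e_0\subset F$ joining the base points of $h_1$ and $h_2$ and missing $a_1\cup a_2$. Once $h$ is filled, $\sigma_e^\eta\sigma_{e_0}^{-\eta}$ and $\sigma_{e'}^\eta\sigma_{e_0}^{-\eta}$ become the same pure class $\psi$. In the notation of Lemma \ref{slide/thm}, applied to the arc $b$, they are $\psi^{(1)}$ and $\psi^{(2)}$. The class $w=\sigma_{e_0}^\eta\Psi$ is pure and fixes $b$, so that lemma gives $\sigma_e^\eta\Psi\sim\sigma_{e'}^\eta\Psi$.

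\smallskip
\emph{Step 2. For every curve $d\subset F$ we have $\sigma_e^\eta t_d\Psi\sim t_d\sigma_e^\eta\Psi$.} Attach a second ear at $\partial_0$, with hole $h$. Push $d$ over it, away from $B$, to get a curve $d'$, and put $p=t_dt_{d'}^{-1}$. The two monodromies stabilize to
$$\sigma_e^\eta\,p\Psi\qquad\text{and}\qquad p\,\sigma_e^\eta\Psi=\sigma_{p(e)}^\eta\,p\Psi .$$
After filling $h$, the map $p$ is isotopic to the identity by an isotopy supported away from $b$. So $p(e)$ is obtained from $e$ by finitely many passes across $h$, and Step 1 applies.

\smallskip
\emph{Step 3.} Applying Step 2 to $t_d^{-1}\Psi$ we get $\sigma_e^\eta\Psi\sim\sigma_{t_d(e)}^\eta\Psi$. Hence $e$ can be replaced by its image under any product of Dehn twists of $F$ and their inverses. Now $e\cap F$ consists of two disjoint arcs from the feet of $B$ to $h_1$ and $h_2$, and their union does not separate $F$. So such products act transitively on the arcs $e$ that match the feet with the holes in a given way. The arc $\Psi(e)$ gives the opposite matching, and $\sigma_{\Psi(e)}^\eta\Psi=\Psi\sigma_e^\eta$ is conjugate to $\sigma_e^\eta\Psi$.
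\end{proof}

\section{Open books from closed braids}\label{braids/sec}

Fix $g\geq0$. Let $F_0$ be the boundary connected sum of $g$ one-holed tori (a disk if $g=0$), with boundary $\partial_0$. Let $\alpha_i,\beta_i$ be curves in the $i$-th torus that meet once, and put $\phi_0=t_{\alpha_1}t_{\beta_1}\cdots t_{\alpha_g}t_{\beta_g}$. The pair $(F_0,\phi_0)$ is an open book of $S^3$, and all closed braids in $S^3$ will refer to it. In a small ball around a point of the binding, they are the classical closed braids.

Choose a trivialization of $TF_0$ for which all the $\alpha_i$ and $\beta_i$ have rotation number zero. It is preserved by $\phi_0$ up to homotopy relative to the boundary. So it extends to a trivialization of the planes tangent to the pages, defined away from the binding and constant along its meridians. We fix such an extension.

A \emph{decorated link} $\LL=(L,r,H)$ consists of two disjoint oriented links $L,H\subset S^3$, where $H$ is labelled, and each component $K$ of $L$ has a framing $f(K)$ and an integer $r(K)\equiv f(K)\pmod 2$. We denote by $M_L$ the result of surgery on $L$, which contains $H$. We denote by $\Z^L$ the free abelian group on the components of $L$, by $K^*$ the elements of the dual basis, and by $A$ the linking matrix. We write $v\cdot w=v^TAw$, and we regard $r$ and $Aw$ as linear forms on $\Z^L$.

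Suppose that $L\cup H$ is a closed braid. Removing a tubular neighborhood of $L$ from a page, we get a surface $F$ with a hole for each strand of $L$ and a marked point for each strand of $H$. Take a flow transverse to the pages that follows $H$, the meridians of the binding, and the framing curves of $L$. Its first return map is a permuting class $\Phi$, whose conjugacy class is invariant under isotopy through closed braids. The components of $L$ correspond to the cycles in which $\Phi$ permutes the holes.

Let $n(K)$ be the number of strands of $K$, and let $\tau(K)$ be the number of positive turns that its framing makes with respect to the fixed trivialization. If $n(K)=1$ for all $K\subset L$, we say that $L$ is \emph{pure}. In this case $(F,\Phi)$ is an open book of $M_L$ with the closed braid $H$.

Multiplying $\Phi$ by $t_h$ adds a positive turn to the framing of a strand. Multiplying by $\rho_e$ inserts a positive crossing and half a positive turn on each of the two strands. Therefore $\sigma_e^\eta$ inserts a crossing of sign $\eta$ and a total of $-\eta$ turns. If the ends of $e$ belong to different components, the effect is their framed band sum. We need this for an arc $e$ joining a hole of a component $K$ to the hole of a new ear, in two cases.
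\begin{itemize}
\item[(M1)] The ear is at $\partial_0$. Its hole corresponds to a $0$-framed meridian of the binding, and $\sigma_e^\eta\Phi$ is a Markov stabilization of $K$. It preserves the framed link, increases $n(K)$ by $1$, and changes $\tau(K)$ by $-\eta$.
\item[(M2)] The ear is at the hole of a component $K_2\neq K$ with $n(K_2)=1$. Its hole corresponds to the framed push-off of $K_2$, and $\sigma_e\Phi$ is a handle addition of $K$ over $K_2$. It increases $n(K)$ by $1$ and changes $\tau(K)$ by $\tau(K_2)-1$.
\end{itemize}
For a classical closed braid, $f(K)-\tau(K)$ is the writhe of $K$, which is congruent to $n(K)-1$ modulo $2$. By (M1) and Theorem \ref{markov/thm}, the congruence $r(K)-\tau(K)\equiv n(K)-1\pmod2$ then holds for every closed braid.

We call a closed braid representative of $\LL$ \emph{admissible} if
$$|r(K)-\tau(K)|\leq n(K)-1\quad\text{for all }K\subset L.$$
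By (M1), admissibility is preserved by Markov stabilizations, and it can always be achieved by them.

Given an admissible closed braid, put $k=\sum_K(n(K)-1)$ and attach ears $B_1,\dots,B_k$ at $\partial_0$. Choose signs $\eta_j$ and arcs $e_j\subset F\cup B_j$, each joining the base points of two holes of $F$ and running once over $B_j$, and put $s_j=\sigma_{e_j}^{-\eta_j}$. We require that $s_k\cdots s_1\Phi$ be pure. Then the $s_j$ induce a minimal factorization into transpositions of the inverse of the permutation of $\Phi$, so exactly $n(K)-1$ of them exchange holes of $K$. We also require that
\begin{equation}\label{signs/eq}
\textstyle\sum_j\eta_j=r(K)-\tau(K),
\end{equation}
where the sum is over these $n(K)-1$ factors. Such choices exist by admissibility. We call the pair
$$(F\cup B_1\cup\dots\cup B_k,\ s_k\cdots s_1\Phi)$$
a \emph{splitting} of the closed braid. It has genus $g$.

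\begin{lemma}\label{choices/thm}
All the splittings of an admissible closed braid are equivalent under $\sim$.
\end{lemma}

\begin{proof}
A cyclic permutation of the factors puts the monodromy in the form $s_j\Psi$, where $\Psi$ is supported away from $B_j$. By Lemma \ref{split/thm}, we can move $B_j$ along the boundary, even past the other ears, and replace $e_j$ by any arc with the same ends that runs once over $B_j$. So the class depends only on the sequence of signed transpositions.

The relation $s_{j+1}s_j=s_j(s_j^{-1}s_{j+1}s_j)$ replaces $e_{j+1}$ by $s_j^{-1}(e_{j+1})$, which still runs once over $B_{j+1}$. Hence the class is invariant under the Hurwitz moves on that sequence, each transposition carrying its sign along.

These moves act transitively on the minimal factorizations of a permutation. To see this classical fact, move to the right all the factors involving a given letter $x$, and reduce their number to one by the move $(x\,y)(x\,z)\mapsto(y\,z)(x\,y)$. The last factor is then determined by the permutation, and we conclude by induction.

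So we can assume that the factors of each cycle are consecutive and have the form $(x_1\,x_2)(x_2\,x_3)\cdots$. For two consecutive transpositions sharing a letter, the cube of the Hurwitz move restores the transpositions and exchanges their signs. Thus only the sums in \eqref{signs/eq} matter.
\end{proof}

\begin{lemma}\label{cancel/thm}
The class of the splittings of an admissible closed braid is not changed by {\rm(M1)}, nor by {\rm(M2)} if $r(K_2)$ is added to $r(K)$.
\end{lemma}

\begin{proof}
Let $\sigma_e^\eta\Phi$ be the new permuting class, with $\eta=1$ in case (M2). Let $h_1$ be the old hole at one end of $e$, let $h_2$ be the new hole at the other end, and let $b$ be the cocore of the new ear. In case (M2) admissibility gives $r(K_2)=\tau(K_2)$. So in both cases $r(K)-\tau(K)$ changes by $\eta$.

Attach one more ear $B'$ at $\partial_0$, and join its hole to $h_1$ by an arc $a\subset F$ that misses $e$. The curve $[a]$ crosses once both $e$ and the cocore $b'$ of $B'$, so the arc $e'=t_{[a]}(e)$ runs once over $B'$. We take $\sigma_{e'}^{-\eta}$ as the first factor of a splitting, and we have
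$$\sigma_{e'}^{-\eta}\sigma_e^\eta=t_{[a]}\,\sigma_e^{-\eta}\,t_{[a]}^{-1}\sigma_e^\eta=t_{[a]}\,t_{[a']}^{-1},\qquad\text{where }a'=\sigma_e^{-\eta}(a).$$
This class is pure, so we can complete the splitting with the factors $s_1,\dots,s_k$ of a splitting of $\Phi$. The resulting monodromy is $s_k\cdots s_1t_{[a]}t_{[a']}^{-1}\Phi$.

The arc $a'$ follows $a$, passes on one side of $h_1$, and then follows $e$ to $h_2$. So $[a']$ crosses $b$ once, while all the other factors fix $b$. Destabilizing along $b$ removes $t_{[a']}^{-1}$. Then destabilizing along $b'$ removes $t_{[a]}$.
\end{proof}

\begin{proposition}\label{theta/thm}
The $\sim$-class $\Theta(\LL)$ of the splittings of an admissible representative of $\LL$ depends only on the isotopy class of $\LL$. It is also invariant under the following moves.
\begin{itemize}
\item[\rm(a)] \emph{Blow-up}: add to $L$ a split unknot with $f=r=\pm1$.
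\item[\rm(b)] \emph{Simple slide}: slide a component $K$ of $L\cup H$, by handle addition, over an unknotted component $K_2$ of $L$ with $r(K_2)=f(K_2)$. If $K\subset L$, add $r(K_2)$ to $r(K)$.
\end{itemize}
\end{proposition}

\begin{proof}
Two admissible representatives have a common Markov stabilization, by Theorem \ref{markov/thm} and Lemma \ref{common/thm}. Stabilizing a component of $L$ preserves the class, by Lemma \ref{cancel/thm}. Stabilizing a component of $H$ has the effect of a Markov stabilization on the splitting. This proves the first assertion.

In (a), represent the new unknot by a small meridian of the binding. This adds an ear and a twist along its hole, which is a genus-preserving stabilization.

In (b), isotope the link and the band of the slide into a small ball around a point of the binding, in such a way that $K_2$ becomes a meridian of the binding. Pull $K$ along the band, until this becomes a short band with a positive half twist between two strands transverse to the pages. Now braid the rest of the link by Alexander's classical procedure, which throws the remaining arcs over or under the whole diagram, band included. Make the closed braid admissible by Markov stabilizations away from the band and from $K_2$. This is possible since $n(K_2)=1$ and $\tau(K_2)=f(K_2)=r(K_2)$. If $K\subset L$, the slide is now (M2), and Lemma \ref{cancel/thm} applies. If $K\subset H$, it is a Markov stabilization about the binding component given by the hole of $K_2$.
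\end{proof}

If $L$ is pure and $r=\tau$, then $\Theta(\LL)$ is just the class of $(F,\Phi)$. In this case we call $\LL$ a \emph{presentation} of $(F,\Phi)$.

\begin{lemma}\label{present/thm}
Every pair of genus $g$ admits a presentation, after genus-preserving stabilizations.
\end{lemma}

\begin{proof}
Choose $\partial_0$. Fill the holes and forget the marked points, so that the monodromy $\phi$ becomes a class $\widehat\phi\in\M(F_0)$. Write $\phi_0=\widehat\phi\,\prod_jt_{d_j}^{\eps_j}$, with $\eps_j=\pm1$ and the curves $d_j$ missing the holes and the marked points. Push each $d_j$ over its own ear at $\partial_0$ to get $d'_j$. Then $\phi\prod_jt_{d'_j}^{\eps_j}$ is an iterated stabilization of $\phi$, which becomes $\phi_0$ when all the holes are filled. So it comes from a framed closed braid in $(F_0,\phi_0)$ with $L$ pure.
\end{proof}

\section{Kirby calculus for decorated links}\label{kirby/sec}

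Let $\approx$ be the equivalence relation on decorated links generated by isotopies, blow-ups and simple slides. By Proposition \ref{theta/thm}, $\Theta$ is constant on its classes. The classes of the decorated links with $H=\emptyset$ form a commutative monoid under split union, which acts on all the classes. We write both operations additively.

\begin{lemma}\label{slides/thm}
By blow-ups and simple slides of a component $K\subset L$ over the new components, $K$ can be made unknotted with $r(K)=f(K)$. Moreover, all the handle slides over components of $L$, and the reversal of the orientation of a component of $L$, preserve the $\approx$-class, provided that $r$ is transformed as a linear form on $\Z^L$.
\end{lemma}

\begin{proof}
Let $D$ be a disk that meets $L\cup H$ in $m$ points of the same sign. Blow up with sign $\eps$, and slide these $m$ strands over the new unknot. For a suitable orientation of the unknot, all these slides are simple. The result is a full twist of sign $\eps$ on the $m$ strands, with $\partial D$ as a new component. We call this \emph{blowing up along $D$}.

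If $D$ meets only $K$, in two points, then $f(K)$ changes by $4\eps$ and $r(K)$ by $2\eps$. Any self-crossing of $K$ can be changed in this way, so we can unknot $K$. Then, changing the crossings of small kinks, we can bring the even number $f(K)-r(K)$ to zero.

Now consider any handle addition over $K$. Choose the above disks disjoint from its band, and blow up along them both before and after the addition. After the addition, each disk meets four strands with the same sign. The two resulting decorated links differ by a simple slide. So all handle additions preserve the class, and so do handle subtractions, which are their inverses.

To reverse $K$, add a split unknot $E$ with $f=r=1$. Slide $E$ over $K$, to get a reversed parallel copy $E-K$ of $K$. Slide $K$ over this copy, so that it becomes a $1$-framed meridian of it, in the class $E$. Finally, slide the copy off this meridian. We are left with $-K$ and a split unknot with $f=r=1$.
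\end{proof}

For $\eps=\pm1$ and $x$ odd, let $[\eps,x]$ be the class of the unknot with $f=\eps$ and $r=x$. By Lemma \ref{slides/thm} we have $[\eps,x]=[\eps,-x]$ and $[\eps,\pm1]=0$. We put
$$J=[1,3].$$

\begin{lemma}\label{J/thm}
The class $J$ is invertible, and $[\eps,x]=\eps\,\frac{x^2-1}8\,J$. Moreover, for every decorated link $(L,r,H)$ and every $w\in\Z^L$,
\begin{equation}\label{shift/eq}
(L,r+2Aw,H)\ \approx\ (L,r,H)+\frac{r(w)+w\cdot w}2\,J.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $v\in\Z^L$ becomes, after handle slides, an unknotted component with framing $\eps=\pm1$. Further slides split this component from the rest of the link. The form $Av$ then vanishes on all the other components and takes the value $\eps$ on $v$. Hence
\begin{equation}\label{reflection/eq}
(L,r+2Av,H)+[\eps,r(v)]\ \approx\ (L,r,H)+[\eps,r(v)+2\eps].
\end{equation}

Write $P(x)=[1,x]$ and $N(x)=[-1,x]$. Apply \eqref{reflection/eq} to $P(x)+P(y)+N(-1-x-y)$, with $v$ the sum of the three components. Here $\eps=1$ and $r(v)=-1$, so
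$$P(x+2)+P(y+2)+N(x+y+3)=P(x)+P(y)+N(x+y+1).$$
For $y=-1$, this says that $P(x)+N(x)$ does not depend on $x$, and so it is zero. For $y=1$, it then becomes $P(x+4)-2P(x+2)+P(x)=J$. Together with $P(\pm1)=0$, this gives the first assertion.

Call $w$ \emph{good} if \eqref{shift/eq} holds for all $r$. Put $q_r(w)=(r(w)+w\cdot w)/2$. Since $q_r(w+w')=q_r(w)+q_{r+2Aw}(w')$, the good vectors form a subgroup. By \eqref{reflection/eq} and the first assertion, all the vectors $v$ as above are good. Now let $K$ be a component of $L$. By blowing up along disks, we can unknot $K$ and then make its framing equal to $1$. So $K+\sum_im_iE_i$ is good for suitable integers $m_i$, in the link obtained by adding to $L$ some split $\pm1$-framed unknots $E_i$. The $E_i$ are good too. Hence $K$ is good in the larger link, and therefore in $L$.
\end{proof}

We use Kirby's theorem \cite{Ki} in the following form (see \cite[Theorem 5.3.6]{GS} and \cite{Ro}). If $(M_L,H)$ and $(M_{L'},H')$ are diffeomorphic, then $L\cup H$ and $L'\cup H'$ are related by isotopies, insertions and deletions of split $\pm1$-framed unknots, and slides of components over the framed ones.

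\begin{proposition}\label{kirby/thm}
Let $\LL=(L,r,H)$ and $\LL'=(L',r',H')$ be decorated links such that $(M_L,H)$ and $(M_{L'},H')$ are diffeomorphic. Then
$$\LL'\approx(L,r+2\omega,H)+kJ$$
for some integral linear form $\omega$ on $\Z^L$ and some $k\in\Z$. Moreover, if $M_L\cong S^3$ and $H=\emptyset$, then $\LL\approx\frac18(r^2-\sign A)\,J$, where $r^2=r^TA^{-1}r$.
\end{proposition}

\begin{proof}
Carry $r'$ along a sequence of Kirby moves from $L'\cup H'$ to $L\cup H$, and correct the orientations at the end. Slides and reversals preserve the class by Lemma \ref{slides/thm}. Each deleted unknot contributes a multiple of $J$ by Lemma \ref{J/thm}. The final decoration of $L$ is congruent to $r$ modulo $2$. This proves the first assertion. For the second one, comparison with the empty link gives $\LL\approx kJ$. The number $\frac18(r^2-\sign A)$ is additive, invariant under $\approx$, and equal to $1$ on $J$. So it equals $k$.
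\end{proof}

\begin{lemma}\label{meridians/thm}
Let $K$ be a component of $L$ and $\eps=\pm1$. Add to $(L,r,H)$ two parallel meridians $h_+,h_-$ of $K$, that link $K$ and each other $\eps$ times and have $f(h_\pm)=r(h_\pm)=\eps\pm1$. The result is equivalent to $(L,r-2\eps K^*,H)$.
\end{lemma}

\begin{proof}
Slide $h_+$ over $h_-$ to get $m=h_+-h_-$. This is a $0$-framed meridian of $h_-$, with $r(m)=2$. Slide $K$ over $m$ to unlink it from $h_-$. This replaces $K$ by $K-\eps m$, with the same framing, and leaves $(L,r-2\eps K^*,H)$ together with a split Hopf link $h_-\cup m$. The Hopf link has framings $(\eps-1,0)$ and decoration $(\eps-1,2)$. Its signature and its $r^2$ both vanish, so its class is zero by Proposition \ref{kirby/thm}.
\end{proof}

\section{The equivalence results at fixed genus}\label{main/sec}

It remains to interpret $\omega$ and $J$ in terms of open books. We denote by $\mu_K\in H_1(M_L)$ the class of the meridian of $K$. Recall that these classes identify $H_1(M_L)$ with the cokernel of $A$, and that $H_2(M_L)=\ker A$.

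\begin{lemma}\label{spinc/thm}
Let $(L,\tau,H)$ be a presentation of an open book $\F$.
\begin{itemize}
\item[\rm(a)] We have $c_1(\s_\F)=\pm\sum_K\tau(K)\mu_K$. In particular, $\tau(\ker A)=\dv(\s_\F)\Z$.
\item[\rm(b)] The special $\partial U$ move of sign $\eps$, with $\gamma$ parallel to the hole of $K$, adds to $L$ the two meridians of Lemma \ref{meridians/thm}. It changes $\s_\F$ by $\kappa\eps\mu_K$, where $\kappa=\pm1$ is a universal sign.
\end{itemize}
\end{lemma}

\begin{proof}
The fixed trivialization gives a nowhere zero section of $\xi_\F$ away from the binding of $\F$. This binding consists of the binding $C_0$ of $(F_0,\phi_0)$ and the cores $C_K$ of the surgery tori. Near each component, the radial vector field is a section of $\xi_\F$ that vanishes transversally along that component. Along a meridian of $C_K$, which is a framing curve of $K$, the radial field makes $\tau(K)$ turns with respect to the trivialization. Along a meridian of $C_0$ it makes none. So $c_1(\s_\F)=[C_0]+\sum_K(1\pm\tau(K))[C_K]$, with a universal sign. The binding is null-homologous and $[C_K]=\pm\mu_K$, again with a universal sign, which proves (a).

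The first assertion of (b) is read off from \eqref{U/eq}: the two new holes correspond to meridians of the binding, and $t_{\gamma'}^\eps t_\gamma^{-\eps}$ gives them a full twist with $K$, leaving the framing of $K$ unchanged. The move replaces the foliation by disks of a solid torus with a fixed model, and the core of that solid torus is homologous to $\eps\mu_K$. So it changes $\s_\F$ by $\kappa\eps\mu_K$, for a universal integer $\kappa$. To compute $\kappa$, let $L=K$ be a $0$-framed meridian of the binding, so that $M_L=S^1\times S^2$ and $c_1=0$. After the move, $\ker A$ is generated by $K-\eps(h_+-h_-)$, on which $\tau$ takes the value $-2\eps$. By (a), $c_1$ becomes twice a generator. Hence $\kappa=\pm1$.
\end{proof}

Let $\J$ be the open book whose page is a disk with two holes $h_1,h_2$ and whose monodromy is $t_{\partial_0}^2t_{h_1}^3t_{h_2}^{-1}$. Let $\overline\J$ be the one with the inverse monodromy.

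\begin{lemma}\label{planarJ/thm}
Both $\J$ and $\overline\J$ are open books of $S^3$. For every decorated link $\LL$, the classes $\Theta(\LL+J)$ and $\Theta(\LL-J)$ contain the boundary connected sums of a splitting of $\LL$ with $\J$ and $\overline\J$, respectively. Moreover, $\lambda(\J)=2$ and $n_-(\J)=0$. In particular, for $g=0$, adding $J$ to a decorated link adds $2$ to $\nu$.
\end{lemma}

\begin{proof}
The open book $\J$ is presented by the classical closed braid with
$$A=Q_\J=\begin{pmatrix}5&2\\2&1\end{pmatrix}\quad\text{and}\quad r=(5,1),$$
which is the $(2,4)$-torus link. Blowing down twice shows that the surgery gives $S^3$. The matrix is positive definite and $r^2=10$, so $n_-(\J)=0$ and the link represents $J$, by Proposition \ref{kirby/thm}. Likewise, its mirror image presents $\overline\J$ and represents $-J$. Placing these links in a small ball around a point of the binding gives the assertion on $\Theta$.

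To compute $\lambda(\J)$, let $W$ be the achiral Lefschetz fibration given by the six twists of the monodromy, $q=1$ of which is negative. We have (see \cite{DGS,EF})
$$\lambda(\J)=\tfrac14\big(c_1^2-3\sign W-2\chi(W)\big)+q+\tfrac12,$$
where $c_1$ evaluates on each vanishing cycle as its rotation number. Call the vanishing cycles $x_1,x_2,x_3$ around $h_1$, $y_1,y_2$ along $\partial_0$, and $z$ around $h_2$. Orient them counterclockwise, so that all the rotation numbers are $1$. The intersection form of $W$ is the restriction of the diagonal form with $x_i^2=y_i^2=-1$ and $z^2=1$. The classes $x_1-x_2$, $x_2-x_3$, $y_1-y_2$ span a negative definite subspace on which $c_1$ vanishes. Its orthogonal complement in $H_2(W;\mathbb Q)$ is spanned by $u=\frac12\sum y_i-\frac13\sum x_i-z$, with $u^2=\frac16$ and $c_1(u)=-1$. So $c_1^2=6$, $\sign W=-2$ and $\chi(W)=5$, which gives $\lambda(\J)=2$. The last assertion follows, since $[\xi]$ and $Q$ are additive under boundary connected sum.
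\end{proof}

The next lemma is the only place where positive genus makes a difference.

\begin{lemma}\label{kill/thm}
If $g\geq1$, then $\Theta(\LL+J)=\Theta(\LL)$ for every decorated link $\LL$.
\end{lemma}

\begin{proof}
Let $\delta$ bound a regular neighborhood of $\alpha_1\cup\beta_1$. Write the chain relation $(t_{\alpha_1}t_{\beta_1})^6t_\delta^{-1}=1$ as $\prod_{j=1}^{13}t_{d_j}^{\eps_j}=1$. Push each $d_j$ over its own ear at $\partial_0$ to get $d_j'$. Let $\LL_0$ be the presentation of the open book with monodromy
$$\textstyle\phi_0\prod_{j=1}^{13}t_{d_j}^{\eps_j}t_{d_j'}^{-\eps_j}.$$
This open book destabilizes to $(F_0,\phi_0)$. More generally, represent $\LL$ by an admissible closed braid in a small ball around a point of the binding, away from these curves and ears. Then a splitting of $\LL+\LL_0$ destabilizes thirteen times to a splitting of $\LL$. So it suffices to prove that $\LL_0\approx J$.

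The $j$-th component of $\LL_0$ is a meridian of the binding that makes a detour once around $d_j$. Shrinking the meridians, we isotope these components to the curves $d_j$ on successive pages. The $j$-th framing is $-\eps_j$ with respect to the page, and $\tau$ is, up to sign, the rotation number of $d_j$. Both facts can be checked in a planar neighborhood of the detour, where $t_{d_j}^{\eps_j}t_{d_j'}^{-\eps_j}$ gives the new strand framing $-\eps_j$ and turns it along with the tangent vector of $d_j$.

So $r=0$ on the first twelve components. Attaching 2-handles to $B^4$ along them gives the Lefschetz fibration with monodromy $(t_{\alpha_1}t_{\beta_1})^7$ on the one-holed torus, up to stabilization. This is the Milnor fiber of $x^2+y^3+z^7$, whose intersection form is unimodular of signature $-8$. The last curve $\delta$ bounds a one-holed torus in its page. Hence it has zero linking number with the others, framing $+1$ and $r=\pm1$. Therefore $r^2-\sign A=1+7=8$, and $\LL_0\approx J$ by Proposition \ref{kirby/thm}.
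\end{proof}

We are now ready for the two main results.

\begin{theorem}\label{class/thm}
Let $\F$ and $\F'$ be open books of genus at most $g$ on a closed, connected, oriented 3-manifold $M$.
\begin{itemize}
\item[\rm(a)] If $g\geq1$, they are stably equivalent in genus $g$ if and only if $\s_\F=\s_{\F'}$.
\item[\rm(b)] If $g=0$, they are stably equivalent in genus $0$ if and only if $\nu(\F)=\nu(\F')$. The planar open books with a given $\spinc$ structure $\s$ form exactly $\dv(\s)/2$ classes if $\dv(\s)\neq0$, and infinitely many otherwise.
\end{itemize}
\end{theorem}

\begin{proof}
The conditions are necessary by Section \ref{ob/sec}. For the converse, notice that in both cases $\s_\F=\s_{\F'}$. After stabilizing, we can assume that both open books have genus $g$. Isotope the link $H$ of Lemma \ref{rigid/thm} to a closed braid in each of them. By Lemma \ref{present/thm}, we can assume that they have presentations $\LL=(L,\tau,H)$ and $\LL'$. By Proposition \ref{kirby/thm},
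$$\LL'\approx(L,\tau+2\omega,H)+kJ.$$

For each component $K$ of $L$, apply to $\F$ the special move of Lemma \ref{spinc/thm}(b) a number $|\omega(K)|$ of times, with sign opposite to that of $\omega(K)$. Then add $|k|$ copies of $\J$ or $\overline\J$, according to the sign of $k$. We obtain an open book $\G$ on $M$, in which $H$ is still braided. By Lemmas \ref{meridians/thm} and \ref{planarJ/thm}, its class is $\Theta(\LL')$. So $\G$ and $\F'$ are stably equivalent, by Lemma \ref{rigid/thm}, and Lemma \ref{spinc/thm}(b) gives
$$0=\s_{\F'}-\s_\F=\s_\G-\s_\F=-\kappa\textstyle\sum_K\omega(K)\mu_K.$$
Hence $\omega=Aw$ for some $w\in\Z^L$. By \eqref{shift/eq}, $\LL'\approx\LL+k'J$ for some $k'\in\Z$.

If $g\geq1$, Lemma \ref{kill/thm} gives $\Theta(\LL')=\Theta(\LL)$, and (a) follows from Lemma \ref{rigid/thm}.

If $g=0$, Lemmas \ref{planarJ/thm} and \ref{rigid/thm} give $\nu(\F')=\nu(\F)+2k'$. So the equality $\nu(\F')=\nu(\F)$ means that $2k'\in\dv(\s_\F)\Z$. By Lemma \ref{spinc/thm}(a), we then have $2k'=\tau(w')$ for some $w'\in\ker A$. Formula \eqref{shift/eq}, applied to $w'$, gives $\LL\approx\LL+k'J$. Again $\Theta(\LL')=\Theta(\LL)$, and Lemma \ref{rigid/thm} applies.

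Finally, every $\spinc$ structure is realized by a planar open book, by Lemma \ref{spinc/thm}(b). The above argument shows that the values of $\nu$ on the planar open books with the same $\spinc$ structure as $\F$ are exactly the classes $\nu(\F)+2k'$, with $k'\in\Z$. Since $\dv(\s_\F)$ is even, this gives the stated count.
\end{proof}

\begin{theorem}\label{one/thm}
Any two open books of genus at most $g$ on a closed, connected, oriented 3-manifold are related by isotopies, stabilizations, destabilizations and at most one special $\partial U$ move, in such a way that all the intermediate open books have genus at most $g$.
\end{theorem}

\begin{proof}
As in the previous proof, we can assume that the open books $\F$ and $\F'$ have genus $g$, and presentations $\LL$ and $\LL'\approx(L,\tau+2\omega,H)+kJ$.

Add to $L$ a number $|k|$ of split unknots, with framing equal to the sign of $k$. Decorate them by $1$ for $\LL$ and by $3$ for $\LL'$. Add one more split unknot with framing $1$, decorated by $-1$ for $\LL$ and by $1$ for $\LL'$. We obtain a single framed link $L_1$ such that
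$$\LL\approx(L_1,r_1,H)\quad\text{and}\quad\LL'\approx(L_1,r_1+2\omega_1,H),$$
where $\omega_1$ takes the value $1$ on the last unknot $E$. Slide every other component over $E$ until $\omega_1$ vanishes on it. By Lemma \ref{slides/thm}, we can thus assume that $\omega_1=K^*$ for a component $K$. By the same lemma, we can also assume that $K$ is unknotted with $r_1(K)=f(K)$. The moves needed for this only slide $K$ over new components, so they preserve the equality $\omega_1=K^*$.

Choose an admissible representative of $(L_1,r_1,H)$ in which $K$ is a meridian of the binding, as in the proof of Proposition \ref{theta/thm}. Its splitting lies in $\Theta(\LL)$, so it is realized by an open book $\G$ on $M$ that is stably equivalent to $\F$ in genus $g$. Apply to $\G$ the special $\partial U$ move with $\eps=-1$ and $\gamma$ parallel to the hole of $K$. The result $\G'$ is a splitting of the same closed braid, with the two meridians of Lemma \ref{meridians/thm} added to $K$. Hence its class is $\Theta(L_1,r_1+2K^*,H)=\Theta(\LL')$. By Lemma \ref{rigid/thm}, $\G'$ is stably equivalent to $\F'$ in genus $g$.
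\end{proof}

Theorem \ref{class/thm}(a) contains the theorem of Giroux and Goodman. For the 3-sphere we get the following sharp form of Harer's conjecture.

\begin{corollary}
Every fibered link in $S^3$ of genus $g\geq1$ is obtained from the unknot by Hopf plumbings followed by deplumbings, through fibered links of genus at most $g$. For a fibered link of genus $0$, the same holds if and only if $\lambda=n_-$. Otherwise, passing through genus $1$ is necessary and sufficient. The invariant $\lambda-n_-$ takes all the even integer values, and no others.
\end{corollary}

\section{Final remarks}

\subparagraph{Contact structures.} By the Giroux correspondence \cite{Gi}, open books supporting isotopic contact structures have a common positive stabilization (see \cite{LV}). Theorem \ref{class/thm}(b) shows that this cannot be achieved at fixed genus, even if negative stabilizations are allowed.

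Indeed, let $\mathcal N$ be the boundary connected sum of two negative Hopf bands. Both $\J$ and $\mathcal N$ have a pair of pants as their page, and both have $\lambda=2$. The unique tight contact structure on $S^3$ has $\lambda=0$ \cite{El2}. So the two supported contact structures are overtwisted, and they are isotopic by \cite{El1}. However, $\nu(\J)=2$ and $\nu(\mathcal N)=0$. Hence $\J$ and $\mathcal N$ have no common planar stabilization of any kind.

\subparagraph{The chain relation.} The planar obstruction is the index $\frac18(r^2-\sign A)$ in disguise. It disappears in positive genus only because the chain relation has index one. That relation also gives an independent move in the contact Kirby calculus of Kegel, Stenhede and V\'ertesi \cite{KSV}.

\subparagraph{What is not controlled.} The genus stays bounded at the expense of the number of binding components, for which we give no estimate. Also, our proofs use Hopf bands of both signs. They do not classify open books up to genus-preserving positive stabilization.

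\end{document}
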